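\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{On Approximating the Rank of a Sparse Matrix:\\ Linear Lower Bounds and the Failure of L\"uck Approximation Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$ we show that there is a constant $\eps>0$ such that $(1+\eps)$-approximating the rank of an $n\times n$ matrix over $\F_p$, with at most three non-zero entries per row and column, takes $\Omega(n/P)$ bits of space in $P$ passes over an insertion-only stream. It also takes $\Omega(n)$ queries. Earlier bounds for the rank and the Schatten norms of sparse matrices have the form $n^{1-g(\eps)}$ and disappear after a constant number of passes. For the real singular values of sparse matrices with bounded integer entries, both limitations are unavoidable.

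The same construction disproves the L\"uck approximation conjecture in every positive characteristic, already for free groups: the growth of mod $p$ Betti numbers along a residual tower of finite covers depends on the tower. Both results come from an explicit family of asymptotically good LDPC codes whose coordinatewise products are also asymptotically good. These are Tanner codes on graphs of constant degree and logarithmic girth. Their local codes are Reed--Solomon codes of rate $\rho$, and their rate is about $\rho^2$, even when $\rho$ is far below the threshold $1/2$ at which counting constraints gives nothing.
\end{abstract}

\section{Introduction}
In an insertion-only matrix stream, the non-zero entries of an $n\times n$ matrix $A$ arrive once each, in an arbitrary order. An algorithm reads the stream one or more times and must estimate a function of $A$ using little memory. We call $A$ \emph{$d$-sparse} if every row and every column has at most $d$ non-zero entries. For constant $d$, such a matrix can be stored in $O(n)$ words, and the question is whether substantially less suffices.

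Li and Woodruff \cite{LW16} studied this question for sums $\sum_i f(\sigma_i)$ over the singular values. They proved that in one pass, a $(1+\eps)$-approximation to a Schatten norm whose exponent is not an even integer needs $n^{1-g(\eps)}$ bits on sparse matrices, where $g(\eps)\to0$ as $\eps\to0$. Their work extended a bound of the same form for the rank, due to Bury and Schwiegelshohn \cite{BS15}. Both rest on the Boolean Hidden Hypermatching problem \cite{VY11}. Multi-pass bounds followed \cite{AKSY20,AN21}; for the rank they say that space $n^{o(1)}$ requires $\Omega(1/\eps)$ passes. Dense matrices are now well understood in several models. Yang \cite{Yang26} proved $n^{2-o(1)}$ bounds for these Schatten norms in linear sketches and turnstile streams, and Sherstov and Storozhenko \cite{SS24} proved a quadratic communication bound for approximating the rank over finite fields.

None of these results gives a linear bound for sparse matrices at a fixed accuracy. The hard instances of \cite{BS15,LW16} are direct sums of blocks whose size depends only on $\eps$, and a few passes suffice to examine a random block. Over the reals this is not an artifact of the instances. The distribution of the singular values of a sparse matrix with bounded entries is \emph{local}: its moments count short closed walks, so it can be estimated from the neighborhoods of a few random rows. For bounded integer entries even the rank is local. This is the content of L\"uck's approximation theorem \cite{Luck94} and of Elek's theorem that Betti numbers are testable \cite{Elek10}.

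The rank over a finite field is the basic invariant that this argument does not reach, since there are no singular values to work with. It gives the dimension of an LDPC code and the mod $p$ homology of a complex. Its locality is also a well-known problem in group theory. Let $A$ be a matrix over the group algebra $K[\Phi]$ of a group $\Phi$ over a field $K$. For a normal subgroup $\Lambda$ of finite index, let $A_\Lambda$ be the matrix over $K$ obtained from the regular representation of $\Phi/\Lambda$. A \emph{residual chain} is a decreasing sequence of such subgroups with trivial intersection. The \emph{L\"uck approximation conjecture} over $K$ asserts that
\[
\frac{\dim_K\ker A_{\Lambda_\ell}}{[\Phi:\Lambda_\ell]}
\]
converges along every residual chain $(\Lambda_\ell)$ to a limit that does not depend on the chain; see the surveys \cite{JZsurvey,Luck16}. It holds in characteristic zero \cite{Luck94,JZ19}, and over every field when $\Phi$ is amenable (see \cite{LLS11,JZsurvey}). In characteristic $p$ the limit exists when the indices are powers of $p$ \cite{BLLS14}. Mod $p$ homology growth can differ from rational homology growth even for aspherical complexes \cite{AOS21}, but to our knowledge independence of the chain was open, including for free groups.

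\subsubsection*{Our Contributions}
{\it The message of this paper is that rank in positive characteristic is not local at all. The real rank of a sparse $0/1$ matrix can be estimated from a constant number of rows and columns. To estimate the rank of the same matrix modulo $2$, one must read a constant fraction of it, and a streaming algorithm with constantly many passes needs linear space.}

A \emph{query} returns the non-zero entries of one chosen row or column. All algorithms may be randomized and must succeed with probability at least $2/3$.

\begin{theorem}[Lower Bound for Rank]\label{thm:main}
For every prime $p$ there is $\eps>0$ such that estimating the rank of a $3$-sparse matrix $A\in\F_p^{n\times n}$ within $\pm\eps n$ requires $\Omega(n/P)$ bits of space in $P$ passes over an insertion-only stream, for every $P\ge1$. The same task requires $\Omega(n)$ queries. In particular, both bounds hold for $(1+\eps)$-approximation.
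\end{theorem}

The query bound is optimal, and the one-pass bound is optimal up to a factor $O(\log n)$. For comparison we record the situation over the reals. The next theorem combines known ideas \cite{Luck94,Elek10,CKSV18}. It shows that the loss $g(\eps)$ in \cite{BS15,LW16} cannot be removed for bounded integer entries.

\begin{theorem}[Upper Bound over the Reals]\label{thm:real}
Fix $d$, $\eps>0$, and a function $f:[0,\infty)\to\R$ that is bounded near $0$ and continuous on $(0,\infty)$. For $d$-sparse matrices with integer entries in $[-d,d]$, the sum $\sum_i f(\sigma_i)$ can be estimated within $\pm\eps n$ in one pass with $O(n^{1-g})$ bits, for a constant $g>0$. It can also be estimated with $O(1)$ queries, and hence with $O(1)$ passes and $O(\log n)$ bits.
\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & \multicolumn{2}{c|}{Over $\R$} & Over $\F_p$\\
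\cline{2-4}
 & Previous lower bound & Theorem~\ref{thm:real} & Theorem~\ref{thm:main}\\
\hline
Space in one pass & $n^{1-g(\eps)}$ \cite{BS15} & $n^{1-\Omega(1)}$ & $\Omega(n)$\\
\hline
Passes with space $n^{o(1)}$ & $\Omega(1/\eps)$ \cite{AN21} & $O(1)$ & $n^{1-o(1)}$\\
\hline
Queries & & $O(1)$ & $\Omega(n)$\\
\hline
\end{tabular}
\caption{\small Estimating the rank of a sparse matrix, for a small constant $\eps$. The upper bounds in the middle column assume bounded integer entries. Hidden constants in the last two columns may depend on $\eps$ and $p$.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} compares these bounds. Together the two theorems also classify all functions of the Smith normal form, the integer analogue of the singular value decomposition: multiples of the real rank can be estimated in sublinear space, and nothing else can (Theorem~\ref{thm:smith}). Our second main result is the following.

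\begin{theorem}[Failure of L\"uck Approximation]\label{thm:luck}
For every prime $p$ there are a finitely generated free group $\Phi$, a matrix $A$ over $\F_p[\Phi]$, and residual chains $(\Lambda_\ell)$ and $(\Lambda'_\ell)$ of subgroups of $p$-power index, such that
\[
\lim_{\ell\to\infty}\frac{\dim\ker A_{\Lambda_\ell}}{[\Phi:\Lambda_\ell]}>0
\qquad\text{and}\qquad
\lim_{\ell\to\infty}\frac{\dim\ker A_{\Lambda'_\ell}}{[\Phi:\Lambda'_\ell]}=0 .
\]
Consequently there is a finite $3$-dimensional complex with free fundamental group whose third mod $p$ Betti number grows linearly along one residual tower of covers and sublinearly along another.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:luck} come from one family of codes. Let $q$ be a power of $p$, let $Q=q^2$, and let $F=\F_Q$. For $\ell\ge1$, let $\Gamma_\ell$ be the group of $2\times2$ matrices over $F[t]/(t^\ell)$ that are congruent to $I$ modulo $t$. Put
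\[
E_1(s)=\begin{pmatrix}1&ts\\0&1\end{pmatrix},\qquad
E_2(s)=\begin{pmatrix}1&0\\ts&1\end{pmatrix},
\]
and embed the additive group of $F$ into $F\times F\times\Gamma_\ell$ in two ways:
\begin{equation}\label{eqn:alpha}
\alpha_1(s)=(s,0,E_1(s)),\qquad \alpha_2(s)=(0,s,E_2(s^q)).
\end{equation}
Let $G_\ell$ be the group generated by the two images. The \emph{lines} through $\omega\in G_\ell$ are the two maps $s\mapsto\omega\alpha_i(s)$. Define
\[
T_k=\{c:G_\ell\to F \;:\; c \text{ is a polynomial of degree at most } k \text{ on every line}\}.
\]
This is a Tanner code \cite{Tanner81,SS96} on the $Q$-regular bipartite graph whose vertices are the cosets $\omega\alpha_i(F)$ and whose edges are the elements of $G_\ell$. The coordinatewise product of a word of $T_k$ and a word of $T_{k'}$ lies in $T_{k+k'}$.

\begin{theorem}[The Codes]\label{thm:codes}
Let $q\ge2^{11}$. The following hold for every $\ell$.
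\begin{enumerate}
\item[(i)] The graph has girth at least $\ell$.
\item[(ii)] For $7q\le k<Q$,
\[
\Big(\frac{k+1-7q}{Q}\Big)^2\le\frac{\dim T_k}{|G_\ell|}\le\Big(\frac{k+1}{Q}\Big)^2 .
\]
\item[(iii)] For $k\le Q/8$, every non-zero word of $T_k$ has at least $|G_\ell|/4$ non-zero coordinates.
\end{enumerate}
\end{theorem}

The point is that $q$ stays fixed as $\ell\to\infty$. For local rate $\rho=(k+1)/Q$, counting constraints only gives rate $2\rho-1$, while products are useful only when $\rho<1/2$. The closest earlier constructions we know are the following. Dinur, Liu and Zhang \cite{DLZ23} placed Reed--Solomon codes on the coset complexes of Kaufman and Oppenheim \cite{KO18}. Their codes are LDPC and can be multiplied, but their constant lower bound on the rate needs a high local rate. Our definition follows theirs, apart from the exponent $q$ in \eqref{eqn:alpha}. Kopparty and Tamo \cite{KT26} obtained positive rate for every $\rho$, on graphs whose degree grows with the block length.

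Our results have limitations. The constant $\eps$ in Theorem~\ref{thm:main} is very small, and for large approximation factors we only obtain polynomial query bounds (Section~\ref{sec:app}). We also do not know whether the real rank of sparse matrices with unbounded entries is local.

\subsubsection*{Technical Overview}
\noindent\textbf{Lower Bound.} Let $C=\ker H$ be an LDPC code. Up to a known additive term, the rank of the sparse matrix
\[
M(b)=\begin{pmatrix}\diag(b)&H^T\\H&0\end{pmatrix}
\]
is the rank of the bilinear form $(c,c')\mapsto\sum_i b_ic_ic'_i$ on $C$. For a random $b$, this form has rank $\Omega(\dim C)$. If $b$ is orthogonal to all products of two codewords, the form is zero. When those products span a code of linear distance, the two kinds of $b$ look the same on any set of $o(n)$ coordinates. The pattern matrix method \cite{Sherstov11} turns this into a communication bound.

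\vskip 1ex
\noindent\textbf{The Codes.} We place the coordinates of $T_k$ on a surface that is an unramified cover of the affine plane, with coordinates $(u,v)$. They lie above the grid $F^2$, and the lines of the code are lifts of the grid lines. A function on the surface that grows slowly at infinity is then a codeword. The degree of the cover tends to infinity with $\ell$, so we need a supply of such functions that is uniform in $\ell$.

Two facts provide it. First, the $j$-th Taylor coefficients of any function on the surface have degree at most $3qj+O(1)$. The additive constant depends on $\ell$, but the slope does not. Second, for $L$ a power of $Q$, a suitable Taylor expansion truncated at order $L$ is an exact $L$-th power. Taking the $L$-th root divides the degree by $L$, which removes the additive constant, and it does not change values in $F$. We obtain functions of degree $O(q)$, much less than $Q$, with arbitrary prescribed values above any one grid point. Multiplying them by Lagrange polynomials in $u$ and $v$ gives the rate.

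\vskip 1ex
\noindent\textbf{A simple example.} The role of the exponent $q$ is visible in the cover $z^Q-z=(v^Q-v)u^q$, which appears when $\ell=3$. The function $z$ is constant on horizontal lines and linear on vertical lines. Its powers $z^j$, $j<Q$, span the functions on the fiber above $(0,0)$, but their degrees are too large. However, $z'=z^q-uv^q$ is linear on horizontal lines and constant on vertical lines. The monomials $z^iz'^j$ with $i,j<q$ span the same functions on that fiber, and they have degree less than $q$ on every line.

\vskip 1ex
\noindent\textbf{Origins.} The construction was suggested by Hilbert modular surfaces modulo an inert prime, whose supersingular locus is a configuration of projective lines \cite{BG99}. Our surface is an elementary function field analogue, defined by Lang's equation \cite{Lang56} in the manner of Drinfeld's shtukas \cite{Drinfeld87}. The root extraction is the Cartier operator. Its use to shrink degrees is familiar from Christol's theorem \cite{Christol79} and from Frobenius proofs of global generation \cite{Keeler08}. No result from these works is needed below.

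\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation}
A code is a subspace $C\subseteq F^N$. Its rate is $\dim C/N$, and its distance is the least number of non-zero coordinates of a non-zero word. An \emph{information set} is a set of $\dim C$ coordinates on which the words of $C$ take all possible values. We write $C*C$ for the span of the coordinatewise products of two words of $C$. The degree of a polynomial is its total degree unless stated otherwise.

\paragraph{Commutative algebra}
Let $S=F[u,v]$. An algebra $S[z_1,\dots,z_r]/(f_1,\dots,f_r)$ in which $\det(\partial f_i/\partial z_j)$ is a unit is \emph{\'etale} over $S$. We use four standard facts.
\begin{enumerate}
\item[(F1)] An \'etale $S$-algebra is a finite product of integral domains, each \'etale over $S$ \cite[\S I.3]{Milne80}.
\item[(F2)] If $R$ is \'etale over $S$, there is a unique $F$-algebra homomorphism $\Theta:R\to R[[\xi,\eta]]$ with $\Theta u=u+\xi$, $\Theta v=v+\eta$, and $\Theta f\equiv f \pmod{\xi,\eta}$ for all $f$. This is the infinitesimal lifting property, or Hensel's lemma \cite[\S I.3]{Milne80}.
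\item[(F3)] A direct summand of a free $S$-module of finite rank is free (the Quillen--Suslin theorem, due to Seshadri for two variables; see \cite{Lam06}).
\item[(F4)] For a non-zero $f\in S$, the orders of vanishing of $f$ at the points of $F^2$ sum to at most $|F|\deg f$ \cite{DKSS13}.
\end{enumerate}

\paragraph{Actions of $p$-groups}
The following bound is also standard.
\begin{lemma}\label{lem:pgroup}
Let a finite $p$-group $\Gamma$ act linearly on a finite-dimensional space $V$ in characteristic $p$, with fixed space $V^\Gamma$. Then $\dim V\le|\Gamma|\dim V^\Gamma$.
\end{lemma}
\begin{proof}
If $\Gamma$ is non-trivial, take a central element $\gamma$ of order $p$. Since $(\gamma-1)^p=0$, we have $\dim V\le p\dim\ker(\gamma-1)$. Apply induction to the action of $\Gamma/\langle\gamma\rangle$ on $\ker(\gamma-1)$.
\end{proof}

\section{Rank}\label{sec:rank}
We begin with a general reduction.

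\begin{theorem}\label{thm:reduction}
Fix a finite field $F$ of characteristic $p$ and constants $d,\beta>0$. Let $N$ be sufficiently large. Let $H$ be a $d$-sparse matrix over $F$ with $N$ columns and at most $2N$ rows. Suppose that $C=\ker H$ has dimension at least $\beta N$ and that $C*C$ has distance at least $\beta N$. Then, for some $n=O(N)$, estimating the rank of $3$-sparse matrices in $\F_p^{n\times n}$ within $\pm\beta N/10$ requires $\Omega(N/P)$ bits in $P$ passes, and $\Omega(N)$ queries.
\end{theorem}

\begin{proof}
Let $D=C*C$. For $b\in F^N$, let $r(b)$ be the rank of the form $\sum_i b_ic_ic_i'$ on $C$.

\emph{The gap.} If $b\in D^\perp$ then $r(b)=0$. Now let $b$ be uniform. Take an information set $J$ of $C$ and the basis of $C$ that restricts to the standard basis on $J$. The matrix of the form is $\diag(b_i)_{i\in J}$ plus a matrix that depends only on the other coordinates of $b$. Fix those coordinates. Scan the indices $i\in J$, and keep $i$ if the principal minor on $i$ and the previously kept indices is non-zero. This minor is an affine function of $b_i$ with non-zero slope. Hence $i$ is kept with probability $1-1/|F|\ge1/2$, whatever happened before. By a Chernoff bound, $r(b)\ge\beta N/4$ with probability $1-o(1)$.

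\emph{The matrix.} Choose bases in which $H=\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$, and eliminate using the two identity blocks of $M(b)$. This gives
\[
\rk M(b)=2\rk H+r(b).
\]
Alice holds $x\in F^{[N]\times\{0,1\}}$. Bob holds $y\in\{0,1\}^N$ and $w\in F^N$. These define $b_i=x_{i,y_i}+w_i$. Start with $M(w)$, and for each pair $(i,j)$ append the diagonal block
\[
\begin{pmatrix}x_{i,j}&1\\1&0\end{pmatrix},\qquad\text{whose inverse is}\qquad\begin{pmatrix}0&1\\1&-x_{i,j}\end{pmatrix}.
\]
For each $i$, let $i'$ be the second index of the block $(i,y_i)$, and put $1$ in positions $(i,i')$ and $(i',i)$. Eliminating the appended blocks leaves the Schur complement $M(b)$. So the rank is $4N+2\rk H+r(b)$.

Next replace each entry by the matrix of multiplication by that entry on $F$, viewed as a vector space over $\F_p$. This multiplies the rank by $[F:\F_p]$. Call the resulting square matrix $B$. It is supported on a fixed pattern with $O(1)$ positions per row and column, which we take to include the diagonal. Each position is assigned in advance to a player who knows its entry.

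Finally we make the matrix $3$-sparse. For each position $(i,j)$ of the pattern introduce variables $X_{ij}$ and $Z_{ij}$. Require the $X$-variables at consecutive positions of a column to be equal. Require $Z_{ij}=Z_{ij^-}+B_{ij}X_{ij}$, where $(i,j^-)$ is the previous position in row $i$; the term $Z_{ij^-}$ is omitted at the first position. Require the last $Z$-variable of each row to vanish. This system has a square $3$-sparse matrix $A$ of order $n=O(N)$, and $\ker A\cong\ker B$. Therefore
\[
\rk A=r_0+[F:\F_p]\,r(b),
\]
where $r_0$ does not depend on the inputs.

Each player can insert their own entries of $A$. A $P$-pass algorithm with space $s$ thus gives a protocol with $O(Ps)$ bits. Since the pattern is fixed, a query can be answered with $O(1)$ bits. Let $\mu_1$ be the uniform distribution on $(x,y,w)$, and let $\mu_0$ be $\mu_1$ conditioned on $b\in D^\perp$. An estimate of $\rk A$ within $\pm\beta N/10$ distinguishes $\mu_0$ from $\mu_1$ with advantage $1/3-o(1)$.

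\emph{The communication bound.} Let $\psi$ be a non-trivial additive character of $F$. The density of $\mu_0$ with respect to $\mu_1$ is $\sum_{c\in D}\psi(c\cdot b)$. Consider a rectangle $\mathcal A\times\mathcal B$, and put $a(z)=\E_x \mathbf 1_{\mathcal A}(x)\psi(z\cdot x)$. Let $c^y$ be the vector with $c_i$ in position $(i,y_i)$ for each $i$, and zeros elsewhere. By Cauchy--Schwarz and orthogonality of characters in $w$,
\[
|(\mu_0-\mu_1)(\mathcal A\times\mathcal B)|^2
=\Big|\E_{y,w}\mathbf 1_{\mathcal B}(y,w)\sum_{c\in D\setminus\{0\}}\psi(c\cdot w)\,a(c^y)\Big|^2
\le\E_y\sum_{c\in D\setminus\{0\}}|a(c^y)|^2 .
\]
A vector $z=c^y$ determines $c$, and it determines $y$ on the support of $c$, which has size at least $\beta N$. The right side is therefore at most $2^{-\beta N}\sum_z|a(z)|^2\le2^{-\beta N}$, by Parseval's identity. A deterministic protocol with $\kappa$ bits has at most $2^\kappa$ rectangles, so its advantage is at most $2^{\kappa-\beta N/2}$. By averaging, the same holds for randomized protocols. Hence $\kappa\ge\beta N/2-2$.
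\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a power $q\ge2^{11}$ of $p$. Let $k=\lfloor Q/16\rfloor$, $C=T_k$, and $N=|G_\ell|$. Each of the $2N/Q$ cosets imposes fewer than $Q$ linear constraints on its $Q$ coordinates. So $C$ is the kernel of a $2Q$-sparse matrix with at most $2N$ rows. By Theorem~\ref{thm:codes}, the rate of $C$ is at least $(1/16-7/q)^2$, and $C*C\subseteq T_{2k}$ has distance at least $N/4$. Thus Theorem~\ref{thm:reduction} applies.

The sizes $|G_\ell|$ tend to infinity by the girth bound, and $|G_{\ell+1}|\le Q^4|G_\ell|$. For every large $n$ we can therefore choose $\ell$ with $N=\Theta(n)$ so that the hard matrices have order at most $n$. We pad them with zeros.
\end{proof}

\section{Proof of Theorem~\ref{thm:codes}}\label{sec:codes}
Fix $\ell$, and write $\Gamma=\Gamma_\ell$, $G=G_\ell$ and $\widehat G=F\times F\times\Gamma$. The group $\Gamma$ has order $Q^{4(\ell-1)}$. Let $e_{12}$ and $e_{21}$ be the off-diagonal matrix units.

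\paragraph{Girth}
Consider a product of $j\ge1$ factors that alternate between $\alpha_1$ and $\alpha_2$, all with non-zero arguments. If $j<\ell$, the coefficient of $t^j$ in its matrix part is a non-zero multiple of an alternating product of $e_{12}$ and $e_{21}$. So the product is not the identity. A cycle of length $j$ gives such a product equal to the identity, which proves (i).

\paragraph{Upper bound on the rate}
For a non-empty union $\Omega\subseteq\widehat G$ of cosets $\omega G$, define $T_k(\Omega)$ by the same conditions on lines. This is a direct sum of copies of $T_k$, so it has the same rate and the same distance as $T_k$. Left translations within the copies, together with permutations of the copies, form a transitive group on $\Omega$ that preserves every $T_k(\Omega)$.

The $p$-group $\Gamma$ acts on $T_k(\widehat G)$ by left translation. The fixed words are the functions on $F^2$ of degree at most $k$ in each variable. Lemma~\ref{lem:pgroup} gives $\dim T_k(\widehat G)\le(k+1)^2|\Gamma|$, which is the upper bound in (ii).

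\paragraph{The surface}
For a commutative ring $B$ of characteristic $p$, let $\tau$ be the ring endomorphism of $B[t]/(t^\ell)$ that fixes $t$ and raises elements of $B$ to the $q$-th power. We apply it to matrices entrywise. Note that $\tau^2$ fixes $\Gamma$ pointwise. Let
\[
S=F[u,v],\qquad x=u^Q-u,\qquad y=v^Q-v .
\]
Let $g=\sum_{i<\ell}g_it^i$ and $h=\sum_{i<\ell}h_it^i$, where $g_0=h_0=I$ and the other $g_i,h_i$ are $2\times2$ matrices of unknowns. Let $\widehat R$ be the $S$-algebra generated by these $8(\ell-1)$ unknowns, subject to
\begin{equation}\label{eqn:lang}
\tau(h)=gE_1(x),\qquad \tau(g)=hE_2(y).
\end{equation}
For $1\le i<\ell$, the coefficients of $t^i$ in these equations are
\[
\tau(h_i)=g_i+x\,g_{i-1}e_{12},\qquad \tau(g_i)=h_i+y\,h_{i-1}e_{21}.
\]
So for each unknown $z$ there is one equation, and it expresses $z^q$ as an affine function of the unknowns. The leading monomials $z^q$ are pairwise coprime. Hence $\widehat R$ is a free $S$-module, with basis the monomials whose exponents are all less than $q$. Its rank is $q^{8(\ell-1)}=|\Gamma|$. The left sides have derivative zero and the right sides have a unitriangular Jacobian, so $\widehat R$ is \'etale over $S$.

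Each $\omega=(a,b,\gamma)\in\widehat G$ gives the solution $(u,v,g,h)=(a,b,\gamma,\tau\gamma)$ of \eqref{eqn:lang}. Elements of $\widehat R$ can therefore be evaluated on $\widehat G$, with values in $F$. The algebra $\widehat R/(u-a,v-b)$ has dimension $|\Gamma|$, and we have found $|\Gamma|$ distinct homomorphisms from it to $F$. It is thus the algebra of all functions on $\{(a,b)\}\times\Gamma$.

The two lines through $\omega$ come from solutions of \eqref{eqn:lang} over the polynomial ring $F[s]$:
\begin{equation}\label{eqn:lines}
\begin{aligned}
(u,v,g,h)&=\big(a+s,\ b,\ \gamma E_1(s),\ \tau(\gamma)E_1(s^q)\big),\\
(u,v,g,h)&=\big(a,\ b+s,\ \gamma E_2(s^q),\ \tau(\gamma)E_2(s)\big).
\end{aligned}
\end{equation}
In the first case $x=s^Q-s$ and $y=0$, and indeed $\tau(h)=\gamma E_1(s^Q)=gE_1(x)$ and $\tau(g)=h$. The second case is symmetric. Substituting an element of $F$ for $s$ gives the points $\omega\alpha_1(s)$ and $\omega\alpha_2(s)$.

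By (F1), $\widehat R$ is a product of domains. Let $R$ be one of the factors. Let $\Omega\subseteq\widehat G$ be the set where the corresponding idempotent takes the value $1$. The only idempotents of $F[s]$ are $0$ and $1$. So for $\omega\in\Omega$, the homomorphisms \eqref{eqn:lines} factor through $R$, and both lines through $\omega$ stay in $\Omega$. Hence $\Omega$ is a union of cosets of $G$. By (F3), $R$ is a free $S$-module of some rank $m\ge1$. Writing $\Omega_{ab}$ for the part of $\Omega$ above $(a,b)\in F^2$, evaluation gives
\begin{equation}\label{eqn:fiber}
R/(u-a,v-b)\cong F^{\Omega_{ab}},\qquad |\Omega_{ab}|=m,\qquad|\Omega|=mQ^2 .
\end{equation}

\paragraph{Growth at infinity}
Fix an $S$-basis of $R$. For $f\in R$, let $|f|$ be the largest degree of its coordinates, with $|0|=-\infty$. There is a constant $c_0\ge0$, depending on $\ell$ and the basis, such that
\[
|f+f'|\le\max\{|f|,|f'|\},\qquad|ff'|\le|f|+|f'|+c_0,\qquad|\pi f|=\deg\pi+|f|\quad(\pi\in S).
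\]
To remove the constant, define
\[
\delta(f)=\limsup_{e\to\infty}\,Q^{-e}\,\big|f^{Q^e}\big| .
\]
Since $f\mapsto f^Q$ is additive, we have
\begin{equation}\label{eqn:delta}
\begin{gathered}
\delta(f)\le|f|+c_0,\qquad\delta(f^Q)=Q\,\delta(f),\\
\delta(f+f')\le\max\{\delta(f),\delta(f')\},\qquad\delta(\pi f)=\deg\pi+\delta(f).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:zeros}
Let $f\in R$ be non-zero. On every line in $\Omega$, $f$ is a polynomial of degree at most $\delta(f)$. Moreover, $f$ vanishes at no more than $\delta(f)|\Omega|/Q$ points of $\Omega$.
\end{lemma}
\begin{proof}
Let $\lambda:R\to F[s]$ be one of the homomorphisms \eqref{eqn:lines}. Since $\lambda(u)$ and $\lambda(v)$ have degree at most $1$, there is a constant $c_\lambda$ with $\deg\lambda(f')\le|f'|+c_\lambda$ for all $f'\in R$. Take $f'=f^{Q^e}$, divide by $Q^e$, and let $e\to\infty$. This gives $\deg\lambda(f)\le\delta(f)$.

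Let $\Nm(f)\in S$ be the determinant of multiplication by $f$ on $R$. It is non-zero because $R$ is a domain. It is multiplicative, and $\deg\Nm(f')\le m(|f'|+c_0)$ for all $f'$. The same limit gives $\deg\Nm(f)\le m\,\delta(f)$. Suppose that $f$ has $j$ zeros in $\Omega_{ab}$. By \eqref{eqn:fiber}, its multiplication matrix has corank $j$ at $(a,b)$, so $\Nm(f)$ vanishes there to order at least $j$. By (F4), the total number of zeros is at most $Qm\,\delta(f)$.
\end{proof}

The next lemma is the critical step. Its bound does not depend on $\ell$. We postpone the proof to Section~\ref{sec:interpolation}.

\begin{lemma}\label{lem:interpolation}
For every $(a,b)\in F^2$, every function $\Omega_{ab}\to F$ is the restriction of some $\phi\in R$ with $\delta(\phi)\le7q$.
\end{lemma}

\paragraph{Lower bound on the rate}
Let $7q\le k<Q$. Consider the sums of terms $\pi\phi$, where $\delta(\phi)\le7q$ and $\pi\in S$ has degree at most $k-7q$ in each variable. Let $C_k$ be the code formed by their evaluations on $\Omega$. Only one of $u,v$ varies along a line, so Lemma~\ref{lem:zeros} gives $C_k\subseteq T_k(\Omega)$.

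Choose $J\subseteq F$ of size $k+1-7q$, and let $\pi_{ab}$ be the Lagrange polynomials of the grid $J^2$. By Lemma~\ref{lem:interpolation}, a sum $\sum_{(a,b)\in J^2}\pi_{ab}\phi_{ab}$ can take arbitrary values on the points above $J^2$. Hence
\begin{equation}\label{eqn:dimC}
\dim C_k\ge m(k+1-7q)^2 .
\end{equation}
Dividing by $|\Omega|=mQ^2$ completes the proof of (ii).

\paragraph{Distance}
It suffices to treat $k=\lfloor Q/8\rfloor$. By (ii), the rate $\varrho$ of $T_k(\Omega)$ is at least $(1/8-7/q)^2>1/75$. We need two properties of $C_{2k}$. First, by (ii) and \eqref{eqn:dimC}, its codimension in $T_{2k}(\Omega)$ is at most
\[
14q(2k+1)m\le\frac{4|\Omega|}{q}\le\frac{|\Omega|}{512}.
\]
Second, by \eqref{eqn:delta} its words come from elements $f$ with $\delta(f)\le4k-7q<Q/2$. By Lemma~\ref{lem:zeros}, its distance exceeds $|\Omega|/2$.

Suppose that a non-zero word of $T_k(\Omega)$ has support smaller than $|\Omega|/4$. Using the transitive group, take images $c_1,\dots,c_j$ of this word until the union of their supports first has size at least $|\Omega|/4$. Let $U_i$ be the union of the first $i$ supports, so that $|U_j|<|\Omega|/2$. Let $V_i$ be the space of words of $T_{2k}(\Omega)$ supported in $U_i$, and let $W_i=U_i\setminus U_{i-1}$.

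The restriction of $T_k(\Omega)$ to any set $W$ has dimension at least $\varrho|W|$. Indeed, a random image of an information set meets $W$ in $\varrho|W|$ points on average. The space $V_i$ contains the products of $c_i$ with all words of $T_k(\Omega)$, and $c_i$ has no zero on $W_i$. So the restriction of $V_i$ to $W_i$ has dimension at least $\varrho|W_i|$. The kernel of this restriction is $V_{i-1}$. Summing over $i$ gives
\[
\dim V_j\ge\varrho|U_j|>\frac{|\Omega|}{300}.
\]
By the first property, $V_j$ contains a non-zero word of $C_{2k}$. This contradicts the second. So the distance is at least $|\Omega|/4\ge|G|/4$, which proves (iii). \qed

\subsection{Proof of Lemma~\ref{lem:interpolation}}\label{sec:interpolation}
Let $\Theta$ be the Taylor expansion from (F2), and write $\Theta f=\sum_{i,j\ge0}(D_{ij}f)\,\xi^i\eta^j$. We use the following estimate, which is proved in Section~\ref{sec:taylor}.

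\begin{lemma}\label{lem:taylor}
For every $f\in R$ there is a constant $c_f$ such that $|D_{ij}f|\le3q(i+j)+c_f$ for all $i,j\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:interpolation}]
Let $L=Q^e$. We first show that $D_{L-1,L-1}f'$ is an $L$-th power in $R$, for every $f'\in R$.

By \eqref{eqn:lang}, $g=\tau(h)E_1(-x)$ and $h=\tau(g)E_2(-y)$. The $S$-span of the $q$-th powers in $R$ is a subring, and by these identities it contains the generators of $R$. So it is all of $R$. Iterating, $R$ is the $S$-span of its $L$-th powers. Since elements of $F$ are $L$-th powers, we can write
\[
f'=\sum_{0\le i,j<L}u^iv^j f_{ij}^{\,L},\qquad f_{ij}\in R .
\]
Modulo $(\xi^L,\eta^L)$ we have $\Theta(f_{ij}^L)=(\Theta f_{ij})^L\equiv f_{ij}^L$, and therefore
\[
\Theta f'\equiv\sum_{0\le i,j<L}(u+\xi)^i(v+\eta)^jf_{ij}^L .
\]
The coefficient of $\xi^{L-1}\eta^{L-1}$ is $f_{L-1,L-1}^L$, as claimed.

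By \eqref{eqn:fiber}, some $f\in R$ has the prescribed values on $\Omega_{ab}$. Apply the claim to $f'=(u-a)^{L-1}(v-b)^{L-1}f$. We obtain $\phi\in R$ with
\[
\phi^L=D_{L-1,L-1}f'=\sum_{0\le i,j<L}\binom{L-1}{i}\binom{L-1}{j}(u-a)^i(v-b)^jD_{ij}f .
\]
On $\Omega_{ab}$ only the term $i=j=0$ survives, so $\phi^L=f$ there. The values of $\phi$ lie in $F$ and $L$ is a power of $|F|$, so $\phi=f$ on $\Omega_{ab}$.

Lemma~\ref{lem:taylor} gives $|\phi^L|\le2L(3q+1)+c_f$. By \eqref{eqn:delta},
\[
\delta(\phi)=\frac{\delta(\phi^L)}{L}\le6q+2+\frac{c_f+c_0}{L}.
\]
The element $f$ does not depend on $L$, so this is at most $7q$ when $L$ is large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:taylor}}\label{sec:taylor}
\begin{proof}
The elements $f$ for which a constant $c_f$ exists form an $F$-subalgebra of $R$, because $\Theta$ is a homomorphism and $|ff'|\le|f|+|f'|+c_0$. This subalgebra contains $u$ and $v$. It remains to treat the entries of the matrices $g_i$ and $h_i$.

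Extend $\Theta$ by $\Theta t=t$. The matrices $g$ and $h$ are invertible, being congruent to $I$ modulo $t$. Define
\[
X=g^{-1}\Theta(g),\qquad Y=h^{-1}\Theta(h).
\]
These are matrices over $R[[\xi,\eta]][t]/(t^\ell)$, and they equal $I$ at $\xi=\eta=0$. On this ring $\tau$ sends $\xi$ to $\xi^q$ and $\eta$ to $\eta^q$, and $\Theta$ commutes with $\tau$. We have $\Theta x=x+\xi^Q-\xi$ and $\Theta y=y+\eta^Q-\eta$. Substituting $g=\tau(h)E_1(-x)$ and $h=\tau(g)E_2(-y)$ gives
\begin{equation}\label{eqn:recursion}
\begin{aligned}
X&=E_1(x)\,\tau(Y)\,E_1(-x)\cdot E_1(\xi-\xi^Q),\\
Y&=E_2(y)\,\tau(X)\,E_2(-y)\cdot E_2(\eta-\eta^Q).
\end{aligned}
\end{equation}

Call the degree in $(\xi,\eta)$ the \emph{order}. We claim that in every order $j\ge1$, all coefficients of $X$ and $Y$ lie in $S$ and have degree at most $3q(j-1)$. We use induction on $j$. By symmetry it suffices to consider $X$.

Let $Z=E_1(x)\tau(Y)E_1(-x)$. Its part of order $0$ is $I$. Its other non-zero parts have orders $qi$ with $i\ge1$, and the part of order $qi$ comes from the part of $Y$ of order $i$. If $qi\le j$ then $i<j$, so the inductive hypothesis applies. The map $\tau$ multiplies degrees by $q$, and conjugation by $E_1(x)$ adds at most $2\deg x=2q^2$. So the coefficients of $Z$ of order $qi\le j$ are polynomials of degree at most
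\[
3q^2(i-1)+2q^2=3q^2i-q^2\le3q(qi-1)\le3q(j-1),
\]
where we used $q\ge3$. The remaining factor $E_1(\xi-\xi^Q)$ in \eqref{eqn:recursion} does not involve $u$ or $v$. Each coefficient of $X$ of order $j$ is therefore an $\F_p$-linear combination of coefficients of $Z$ of order at most $j$. This proves the claim.

Finally, $\Theta(g)=gX$ and $\Theta(h)=hY$. Let $z$ be an entry of one of the matrices $g_i$ or $h_i$. By the claim, every Taylor coefficient of $z$ of order $j$ is a combination of the finitely many entries of these matrices, with coefficients in $S$ of degree at most $3qj$. This gives the required bound for $z$.
\end{proof}

\section{Algorithm over the Reals}\label{sec:real}
\begin{proof}[Proof of Theorem~\ref{thm:real}]
We may assume $d\ge2$. The eigenvalues of $B=A^TA$ lie in $[0,d^4]$. Following L\"uck \cite{Luck94}, observe that the product of the non-zero eigenvalues is a positive integer, since up to sign it is a coefficient of the characteristic polynomial. Hence, for $0<\zeta<1$, at most $4n\log d/\log(1/\zeta)$ eigenvalues lie in $(0,\zeta)$.

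Replace the function $\lambda\mapsto f(\sqrt\lambda)$ on $[0,\zeta]$ by its linear interpolation between the endpoints. For a small enough constant $\zeta$, this changes the sum by at most $\eps n/4$. The new function is continuous. By the Weierstrass theorem there is a fixed polynomial $\pi$, of some degree $k\ge1$, with
\[
\Big|\tr\pi(B)-\sum_if(\sigma_i)\Big|\le\frac{\eps n}{2}.
\]
Each diagonal entry of $\pi(B)$ is bounded and can be computed with $O(1)$ queries. Averaging $O(1)$ random diagonal entries gives the query algorithm.

For one pass, expand $\tr\pi(B)-n\pi(0)$ as a sum over closed walks. There are $O(n)$ bounded terms. Each involves at most $2k$ non-zero entries of $A$ and shares entries with $O(1)$ other terms. Store each arriving entry independently with probability $\theta=n^{-1/(4k)}$. Sum the terms whose entries were all stored, giving weight $\theta^{-j}$ to a term with $j$ distinct entries. This estimator is unbiased, and its variance is $O(n\theta^{-2k})=O(n^{3/2})$. Chebyshev's inequality gives the required accuracy. The space is $O(\theta n\log n)$ bits, if we abort in the unlikely event that more than $2\theta dn$ entries are selected.
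\end{proof}

\section{General Functions and Applications}\label{sec:app}
An integer matrix can be written as $U\diag(s_1,\dots,s_n)V$, where $U,V\in GL_n(\Z)$ and the non-negative integers $s_1\mid s_2\mid\cdots\mid s_n$ are its \emph{invariant factors}. For sums over the invariant factors we obtain a complete dichotomy.

\begin{theorem}\label{thm:smith}
Let $f:\Z_{\ge0}\to\R$ with $f(0)=0$. Consider estimating $\sum_if(s_i)$ within $\pm\eps n$, for $d$-sparse matrices with integer entries in $[-d,d]$. If $f$ is constant on the positive integers, the upper bounds of Theorem~\ref{thm:real} hold for all $d$ and $\eps$. Otherwise the lower bounds of Theorem~\ref{thm:main} hold for some $d$ and $\eps>0$.
\end{theorem}
\begin{proof}
In the first case the sum is a multiple of the real rank. In the second case there are an integer $c\ge1$ and a prime $p$ with $f(c)\ne f(cp)$. Given a $3$-sparse matrix of rank $r$ over $\F_p$, lift it to an integer matrix $A$ with entries in $\{0,\dots,p-1\}$. The cokernel of $(A\ \ pI)$ is $(\Z/p)^{n-r}$. So the non-zero invariant factors of $c\left(\begin{smallmatrix}A&pI\\0&0\end{smallmatrix}\right)$ are $c$, with multiplicity $r$, and $cp$, with multiplicity $n-r$. The sum equals $nf(cp)+r(f(c)-f(cp))$, and Theorem~\ref{thm:main} applies.
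\end{proof}

We can also treat larger approximation factors in the query model. The ranks in the two cases of our hard instance differ by a constant factor greater than $1$. The tensor power $A^{\otimes j}$ is $3^j$-sparse and has rank $(\rk A)^j$, and a query to it costs $j$ queries to $A$. So there is $c=c(p)>0$ such that, for every fixed $d=3^j$, approximating the rank of $d$-sparse $n\times n$ matrices over $\F_p$ within a factor $d^c$ takes $\Omega(n^{1/j})$ queries.

It remains to prove Theorem~\ref{thm:luck}.

\subsection{L\"uck Approximation}
\begin{proof}[Proof of Theorem~\ref{thm:luck}]
Fix a power $q\ge2^{11}$ of $p$, and let $k=\lfloor Q/16\rfloor$. It suffices to find a matrix over $F[\Phi]$. Writing its coefficients as matrices over $\F_p$ then multiplies all kernel dimensions by $[F:\F_p]$.

Let $\Pi$ be the free product of two copies of the additive group of $F$, with inclusions $\iota_1$ and $\iota_2$. Let $\Phi$ be the kernel of the natural map $\Pi\to F^2$. Put
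\[
\gamma_{ab}=\iota_2(b)\iota_1(a)\iota_2(-b)\iota_1(-a).
\]
The group $\Phi$ is free on the $r=(Q-1)^2$ elements $\gamma_{ab}$ with $ab\ne0$ \cite[\S I.1.3]{Serre80}, and $\gamma_{ab}=1$ when $ab=0$. Let $A$ be the matrix over $F[\Phi]$ of the linear system
\begin{equation}\label{eqn:system}
f_b(a)=\gamma_{ab}\,f'_a(b)\qquad(a,b\in F).
\end{equation}
The unknowns are the coefficients of $2Q$ polynomials $f_b$ and $f'_a$ of degree at most $k$.

Let $\Lambda$ be a normal subgroup of $\Phi$ of finite index. In $A_\Lambda$ the unknowns are functions on $\Phi/\Lambda$, and $\Phi$ acts on them by right translation. Given a function $c$ on $\Lambda\backslash\Pi$, set
\[
f_b(a)(\varphi)=c(\varphi\,\iota_2(b)\iota_1(a)),\qquad f'_a(b)(\varphi)=c(\varphi\,\iota_1(a)\iota_2(b))\qquad(\varphi\in\Phi/\Lambda).
\]
Since $\iota_2(b)\iota_1(a)=\gamma_{ab}\iota_1(a)\iota_2(b)$, this identifies $\ker A_\Lambda$ with the functions on $\Lambda\backslash\Pi$ that have degree at most $k$ on every line $s\mapsto\omega\iota_i(s)$.

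Write $\nu(\Lambda)=\dim\ker A_\Lambda/[\Phi:\Lambda]$. Suppose that $\Lambda'\subseteq\Lambda$ is also normal in $\Phi$ and that $\Lambda/\Lambda'$ is a finite $p$-group. This group acts on $\ker A_{\Lambda'}$ by left translation, with fixed space $\ker A_\Lambda$. Lemma~\ref{lem:pgroup} gives
\begin{equation}\label{eqn:monotone}
\nu(\Lambda')\le\nu(\Lambda).
\end{equation}

\emph{The first chain.} Let $\Lambda_\ell$ be the kernel of the surjection $\Pi\to G_\ell$ that sends $\iota_i(s)$ to $\alpha_i(s)$. These subgroups lie in $\Phi$, decrease with $\ell$, and have $p$-power index. The computation that proved the girth bound shows that their intersection is trivial. The kernel of $A_{\Lambda_\ell}$ is $T_k$, and $[\Phi:\Lambda_\ell]=|G_\ell|/Q^2$. By Theorem~\ref{thm:codes},
\[
\nu(\Lambda_\ell)\ge(k+1-7q)^2>0\qquad\text{for all }\ell .
\]
The limit exists by \eqref{eqn:monotone}.

\emph{The second chain.} Regard the $r$ free generators as commuting variables. We claim that $A$ then has full column rank. It suffices to find one substitution for which \eqref{eqn:system} has only the zero solution. Choose $J\subseteq F\setminus\{0\}$ of size $k+1$. For $ab\ne0$, substitute $\gamma_{ab}=0$ if $a/b\in J$, and $\gamma_{ab}=1$ otherwise. Each $f_b$ with $b\ne0$ has $k+1$ zeros, so it vanishes. Each $f'_a$ then has at least $Q-k-2>k$ zeros, so it vanishes too. Finally $f_0(a)=f'_a(0)=0$ for all $a$. This proves the claim, so some maximal minor $\Delta$ of $A$ is a non-zero polynomial.

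Let $M=p^\ell$, and let $\Lambda''_\ell$ be the kernel of the natural map $\Phi\to(\Z/M)^r$. The group algebra of the quotient is
\[
B=F[X_1,\dots,X_r]/(X_1^M-1,\dots,X_r^M-1).
\]
By Cramer's rule, $\Delta$ annihilates each of the $2Q(k+1)$ coordinates of a solution of \eqref{eqn:system} over $B$. The annihilator of $\Delta$ in $B$ has the same dimension as $B/\Delta B$. That quotient is spanned by the monomials with exponents less than $M$ that are not divisible by the leading monomial of $\Delta$. There are at most $M^{r-1}\deg\Delta$ of them. Hence
\[
\nu(\Lambda''_\ell)\le\frac{2Q(k+1)\deg\Delta}{p^\ell}.
\]
Now put $\Lambda'_\ell=\Lambda_\ell\cap\Lambda''_\ell$. This is a residual chain of subgroups of $p$-power index, and \eqref{eqn:monotone} gives $\nu(\Lambda'_\ell)\le\nu(\Lambda''_\ell)\to0$.

\emph{The complex.} Lift the matrix from $\F_p[\Phi]$ to $\Z[\Phi]$. Take a wedge of $r$ circles and of one $2$-sphere for each row. Its fundamental group is $\Phi$, and its second homotopy group is the free $\Z[\Phi]$-module on the spheres. We can therefore attach one $3$-cell for each column so that the lifted matrix is the top boundary map of the universal cover. The cover corresponding to $\Lambda$ has third mod $p$ Betti number $\dim_{\F_p}\ker A_\Lambda$. The two chains above give the two towers.
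\end{proof}

\end{document}
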